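\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Non-uniqueness of the one-dependent four-coloring]{The one-dependent four-coloring of the integers is not unique}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a family of substitutions on noncommutative polynomials which preserve boolean factorization through an invariant projection. They come from the Nahm equations and their Darboux transformations. We show that one of these substitutions has nonnegative coefficients and geometric tails. As a consequence, there are uncountably many stationary $1$-dependent $4$-colorings of the integers, which disproves a conjecture of Holroyd and Liggett. In the last section, we show that the stationary $2$-dependent $3$-coloring is not unique either, and that the conjecture becomes true if one requires invariance under quantum permutations of the colors.
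\end{abstract}

\section{Introduction}

A process indexed by $\Z$ is $k$-dependent if its restrictions to any two sets at distance greater than $k$ are independent. The first examples are the block factors of independent sequences. Stationary $1$-dependent processes which are not two-block factors were found by Aaronson, Gilat, Keane and de Valk \cite{AGKV}. Later, Burton, Goulet and Meester \cite{BGM} found one which is not a block factor at all. A $q$-coloring is a process with $q$ values in which neighbors always differ. No coloring is a block factor, and Schramm showed that there is no stationary $1$-dependent $3$-coloring, see \cite{HSW}.

In \cite{HL}, Holroyd and Liggett constructed a stationary $1$-dependent $4$-coloring and a stationary $2$-dependent $3$-coloring. They conjectured that the first is the only stationary $1$-dependent $4$-coloring of $\Z$, and asked whether the second is unique as well. They proved that the set of sites of any one color has the same law in all stationary $1$-dependent $4$-colorings. Further constructions \cite{HL2}, \cite{HHL} need more colors or a longer range of dependence, and Levy \cite{Le} showed that the original insertion procedure gives essentially nothing new on other weighted graphs. To our knowledge, both uniqueness questions have remained open. The purpose of this paper is to answer them.

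\begin{theorem}\label{main}
There is $z_0>0$ such that for every $z\in(0,z_0)$ the following exist:
\begin{itemize}
\item[a)] a stationary $1$-dependent $4$-coloring $X$ of $\Z$ such that
$$\mathbb P(X_1,\dots,X_n\in\{1,2\})^{1/n}\rightarrow z;$$
\item[b)] a stationary $2$-dependent $3$-coloring $X$ of $\Z$ such that
$$\mathbb P(X_1,\dots,X_n\in\{1,2\})^{1/n}\rightarrow 2z.$$
\end{itemize}
In particular, there are uncountably many colorings of each kind.
\end{theorem}

For the colorings of \cite{HL}, both limits are $0$.

Our setting resembles that of Liu's de Finetti theorem for boolean independence \cite{Liu}. There, a semigroup acts linearly on noncommutative polynomials, and a summation relation is required to hold only against an invariant projection. Factorization of moments is then forced by evaluating the symmetry in an explicit matrix model, where this projection has rank one, and passing to a limit. We borrow Liu's language, for the colors instead of the sites: one-dependence is a boolean factorization in which the sum of the colors plays the role of the projection. We look for substitutions which preserve it, and test them in a model built from the Pauli matrices, where the sum of the colors becomes an invariant projection of rank one. The same matrices relate the quantum permutation group $A_s(4)$ to $SO(3)$, see \cite{BC}.

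In this model, the insertion procedure of Holroyd and Liggett turns into the Nahm equations. Their Lax form \cite{Hi} and the method of refactorization \cite{MV}, \cite{MS} are classical, and they supply further substitutions. These have coefficients of both signs. Most of our work is to show that a product of twelve of them, followed by a long period of insertion, has nonnegative coefficients. For this we use a minimality argument of Choquet--Deny type and a multiscale Peierls argument.

The paper is arranged in the following way. Section 2 fixes notation. In Section 3, we construct the substitution and show that it preserves the matrices which test $1$-dependence. In Section 4, we estimate its coefficients. In Section 5, we prove positivity on words with a bounded number of runs, and in Section 6, on all words. In Section 7, we prove part a) of the main theorem. In Section 8, we prove part b) and characterize the coloring of Holroyd and Liggett by its quantum symmetry.

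\section{Preliminaries and Notation}

The letters $c$ and $C$, when they denote constants, are positive and may change from line to line.

\subsection{Colorings}
The four colors will be the elements of the Klein group $V=\{0,1,2,3\}$, where $a+a=0$ and $1+2=3$. The law of a stationary $V$-valued process is a linear functional $p$ on $\C\langle x_0,\dots,x_3\rangle$. The process is $1$-dependent if and only if
\begin{equation}\label{boolean}
p\big(f\,(x_0+x_1+x_2+x_3)\,g\big)=p(f)p(g)\qquad\text{for all }f,g.
\end{equation}

\begin{theorem}[\cite{HL}]\label{HL}
For $x\in V^n$, let $B(x)$ be the number of orders in which the entries of $x$ can be deleted so that neighbors differ at every stage, including the initial one. Then $B(x)/(2^n(n+1)!)$ are the cylinder probabilities of a stationary $1$-dependent $4$-coloring.
\end{theorem}

This coloring is invariant under permutations of the colors, and an alternating word of length $n$ has probability $1/(2(n+1)!)$.

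Stationary colorings which are invariant under adding a constant correspond to stationary laws $\mu$ of the increments $X_{k-1}+X_k\in\{1,2,3\}$. For these colorings, \eqref{boolean} reads
\begin{equation}\label{incr}
\mu_g(u,v):=\sum_{a+b=g}\mu(uabv)=\tfrac14\mu(u)\mu(v)
\end{equation}
for all $g\in V$ and all words $u,v$ in the letters $1,2,3$.

\subsection{Words and kernels}
Until Section 8, words are in the letters $1,2,3$. A word $w$ has length $|w|$ and sum $[w]\in V$. Its \emph{sites} are $0,\dots,|w|$, and the \emph{color} of site $k$ is the sum of the first $k$ letters. A \emph{run} is a maximal constant subword, and a \emph{junction} is a site between two runs. A run is \emph{inner} if it is neither first nor last. Let $m(w)$ be the number of runs and $\pi(w)$ the product of the lengths of the inner runs.

A word is \emph{admissible} if it is a letter, or if it is nonconstant and has nonzero sum. A \emph{parsing} is a factorization $w=w_1\cdots w_r$ into admissible \emph{blocks}. Its \emph{parent} is the word $[w_1]\cdots[w_r]$, and its \emph{cuts} are the end sites of the blocks.

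\begin{definition}
A \emph{kernel} is a real function $G$ on words which equals $1$ on letters and vanishes off the admissible words. We identify it with the triple of series $G_a(E)=\sum_{[w]=a}G(w)E_w$, where $E_w$ is the monomial in noncommuting variables $E_1,E_2,E_3$ indexed by $w$. Composition is given by
$$(F\circ G)(w)=\sum_{w=w_1\cdots w_r}F([w_1]\cdots[w_r])\,G(w_1)\cdots G(w_r).$$
\end{definition}

A \emph{merge} replaces two adjacent distinct letters by their sum. Equivalently, it deletes a site whose neighbors have different colors.

\begin{lemma}\label{merge}
A nonconstant word of length at least $4$ can be merged to a nonconstant word. Every admissible word can be reduced to a letter by merges.
\end{lemma}
\begin{proof}
If some merge gives a constant word, then the word is $c^kabc^l$ with $a+b=c$ and $k+l\ge2$. By symmetry, let $k\geq1$. Merging $ca$ gives $c^{k-1}bbc^l$, which is nonconstant. Finally, any merge of an admissible word of length $2$ or $3$ is admissible.
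\end{proof}

For $k=|w|-|y|$, let $\Phi_\tau(y|w)$ be $\tau^k/k!$ times the number of merge sequences from $w$ to $y$. For admissible $w$, put $\Phi_\tau(w)=\Phi_\tau([w]\,|w)$. By shuffling merge sequences, $\Phi_\tau(y|w)$ is the sum of $\prod\Phi_\tau(w_k)$ over the parsings with parent $y$. Hence $\Phi_\tau$ is a kernel and $\Phi_\theta\circ\Phi_\tau=\Phi_{\theta+\tau}$. Considering the first and the last merge, we get
\begin{equation}\label{flow}
\partial_\tau\Phi_\tau(w)=\sum_{w\to w'}\Phi_\tau(w'),\qquad \dot E_1=E_2E_3+E_3E_2\quad\text{and cyclically},
\end{equation}
where the second equation is satisfied by $E(\tau)=\Phi_\tau(E)$.

Call an assignment of deletion times to a set of sites \emph{valid} if, at every moment, consecutive surviving sites have different colors. Then $\Phi_\tau(w)$ is the volume of the valid assignments in which the inner sites have times in $[0,\tau]$ and the two end sites are never deleted. The restriction of a valid assignment to consecutive sites of the set is again valid.

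\subsection{The Pauli model}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, with $\sigma_1\sigma_2=i\sigma_3$, and let $\sigma_0=1$. Write $\sigma_w=\epsilon(w)\sigma_{[w]}$, where $|\epsilon(w)|=1$. The matrices $\sigma_g\otimes\bar\sigma_g$ represent $V$, and
\begin{equation}\label{proj}
\p=\frac14\sum_{g\in V}\sigma_g\otimes\bar\sigma_g
\end{equation}
is the rank one projection onto their common fixed vector $\Omega=|00\rangle+|11\rangle$. We call $\p$ the \emph{invariant projection}.

For a kernel $G$, put $\wt G_a(Y)=\sum_{[w]=a}G(w)\epsilon(w)^{-1}Y_w$. Then
\begin{equation}\label{twist}
\wt G_a(E\otimes\sigma)=G_a(E)\otimes\sigma_a,\qquad G_a(Y\otimes\bar\sigma)=\wt G_a(Y)\otimes\bar\sigma_a,
\end{equation}
where $E\otimes\sigma$ is the triple $(E_a\otimes\sigma_a)$. So $G\mapsto\wt G$ respects composition. Comparing coefficients, a triple of series in $Y$ comes from a kernel provided that
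\begin{itemize}
\item it fixes every commuting triple;
\item it commutes with the three half-turns, which negate two of the $Y_a$;
\item it commutes with the antilinear automorphism which negates one $Y_a$ and fixes the other two.
\end{itemize}
Given the second condition, the choice of $a$ in the third is irrelevant. By \eqref{flow}, $\wt\Phi_\tau$ is the flow of the Nahm equations
$$\dot Y_1=-i[Y_2,Y_3]\quad\text{and cyclically}.$$
This flow commutes with rotations of the triple and with $Y\mapsto -Y^t$, where transposition reverses monomials.

\section{Darboux transformations}

Put $Y_+=(Y_2+iY_3)/2$, $Y_-=-(Y_2-iY_3)/2$ and
$$A(Y;\zeta)=Y_1+\zeta Y_++\zeta^{-1}Y_-.$$

\begin{definition}
A map $Y\mapsto Y'$ is a \emph{dressing} if, possibly after a cyclic relabeling of the axes,
$$A(Y';\zeta)=g_\pm A(Y;\zeta)g_\pm^{-1},\qquad g_-^{-1}g_+=f(A(Y;\zeta)).$$
Here $f$ is a scalar function, analytic at $0$, and $g_\pm$ are series in $Y$ with constant term $1$. The series $g_+$ contains only nonnegative powers of $\zeta$ and $g_-$ only nonpositive ones. Both converge absolutely on $|\zeta|=1$ for matrices $Y$ of small norm.
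\end{definition}

Two such factorizations of the same $f(A)$ differ by a common left factor which does not depend on $\zeta$.

The Nahm equations can be written as
$$\dot A=[A,Y_1+2\zeta Y_+]=-[A,Y_1+2\zeta^{-1}Y_-].$$
So $\wt\Phi_\tau$ is a dressing, with $\dot g_\pm=\mp(Y_1+2\zeta^{\pm1}Y_\pm)g_\pm$ and $f(A)=e^{-2\tau A}$.

Next, define series $\beta$ and $h$ by
\begin{equation}\label{riccati}
\beta=Y_-+\beta Y_1+\beta^2Y_+,\qquad h=1-Y_1-\beta Y_+.
\end{equation}
Then $1-A=(1-\zeta^{-1}\beta)(h-\zeta Y_+)$. Exchanging the two factors gives the \emph{Darboux transformation} $\Psi:Y\mapsto Y'$, where
\begin{equation}\label{darboux}
Y'_+=Y_+,\qquad Y'_1=Y_1+[\beta,Y_+],\qquad Y'_-=Y_-+[h,\beta].
\end{equation}
It is a dressing with $f(A)=1-A$ and $g_+=h-\zeta Y_+$. It commutes with the half-turn about the first axis, but not with $\rho Y=(-Y_1,Y_2,-Y_3)$, so we symmetrize it.

Since $A(\rho Y;\zeta)=-A(Y;1/\zeta)$, the map $\Psi^\rho=\rho\Psi\rho$ is a dressing with $f(A)=(1+A)^{-1}$. Therefore $U=\Psi^\rho\Psi$ and $\rho U\rho=\Psi\Psi^\rho$ are both dressings with $f(A)=(1-A)(1+A)^{-1}$. If $g_\pm$ are the factors of $U$, those of $\rho U\rho$ are $g_\mp(\rho Y;1/\zeta)$. Hence
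$$g_\mp(\rho Y;1/\zeta)=\gamma(Y)g_\pm(Y;\zeta)$$
for some series $\gamma$. Applying this relation twice, and evaluating it at $\zeta=0$, we get
\begin{equation}\label{gamma}
\gamma(\rho Y)=\gamma(Y)^{-1},\qquad \gamma(Y)=h(\Psi^\rho Y)h(Y)^{-1}.
\end{equation}
As $\rho U\rho=\gamma U\gamma^{-1}$, the dressing
$$U_1(Y)=(1+\gamma(Y))\,U(Y)\,(1+\gamma(Y))^{-1}$$
commutes with all three half-turns. It fixes commuting triples and has real coefficients in $Y_1,Y_\pm$, so it comes from a kernel. Let $U_2$ and $U_3$ be its cyclic relabelings.

\begin{definition}
Let $S'=U_3U_2U_1$ and $S''(Y)=-S'(-Y^t)^t$. We denote by $S$ the kernel with $\wt S=S''S'$, and put
$$K_\tau=\Phi_\tau\circ S.$$
\end{definition}

Conjugating a dressing by $Y\mapsto-Y^t$ gives a dressing, whose factors are the inverse transposes. Thus $\wt K_\tau$ is a composition of dressings.

\begin{definition}
Let $Y'$ and $Y''$ be triples of matrices. A \emph{bridge} between them is a triple
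$$Y_a=\begin{pmatrix}Y'_a&x\sigma_a&0\\0&0&\sigma_ay\\0&0&Y''_a\end{pmatrix},$$
where the middle block acts on $\C^2$. We denote it by $(Y',x,y,Y'')$.
\end{definition}

\begin{proposition}\label{bridge}
On bridges of small norm, $\wt K_\tau(Y',x,y,Y'')$ is conjugate, by a unipotent block upper triangular matrix, to a bridge
$$(\wt K_\tau(Y'),\hat x,\hat y,\wt K_\tau(Y'')).$$
Here $\hat x$ is a linear function of $x$ determined by $Y'$, and $\hat y$ is a linear function of $y$ determined by $Y''$.
\end{proposition}
\begin{proof}
Noncommutative series commute with conjugation, so it suffices to treat one dressing. In a suitable basis of $\C^2$, we have $A(\sigma;\zeta)=\zeta^{-1}\kappa\eta$, where $\kappa=(\zeta,-1)^t$ and $\eta=(1,\zeta)$. Since $\eta\kappa=0$, the matrix functions
$$\begin{pmatrix}*&p(\zeta)\eta&0\\0&\text{scalar}&\kappa q(\zeta)\\0&0&*\end{pmatrix}$$
form an algebra, which contains $A$. Let $p,q$ be the entries of $f(A)$ in this form. They are linear in $x$ and in $y$, respectively.

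We factor $f(A)$ inside this algebra. Let $g'_\pm$ and $g''_\pm$ be the factors of the dressing at $Y'$ and $Y''$. Let $g_\pm$ have diagonal $(g'_\pm,1,g''_\pm)$ and entries $p_\pm,q_\pm$. The equation $g_-f(A)=g_+$ becomes
$$p_+-p_-=g'_-p,\qquad q_+(g''_+)^{-1}-q_-(g''_-)^{-1}=q(g''_+)^{-1}.$$
We solve it by splitting the right sides into nonnegative and negative powers of $\zeta$. Then $g_+$ has only nonnegative powers, and $g_-$ only nonpositive ones.

The matrix $g_+Ag_+^{-1}=g_-Ag_-^{-1}$ lies in the algebra, has zero middle block, and contains only $\zeta^{-1},1,\zeta$. Its entries $p,q$ therefore contain only $\zeta^{-1}$ and $1$. So they equal $\zeta^{-1}\hat x\kappa$ and $\zeta^{-1}\eta\hat y$ for unique $\hat x,\hat y$, which depend on the data as stated. Finally, the factors of the dressing at the bridge itself are block upper triangular, with the same diagonal as $g_\pm$. Hence they differ from $g_\pm$ by a constant unipotent factor.
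\end{proof}

\section{Estimates for the kernel $S$}

At a scalar point $\bv\in\C^3$, equation \eqref{riccati} gives
$$h_\bv=\frac{1-\bv_1+r_\bv}2,\qquad \beta_\bv=\frac{\bv_-}{h_\bv},\qquad r_\bv=\sqrt{(1-\bv_1)^2+\bv_2^2+\bv_3^2}.$$
We put $d(\bu,\bv)=h_\bv-\beta_\bu\bv_+$, and denote the standard basis of $\C^3$ by $\be_1,\be_2,\be_3$.

\begin{proposition}\label{Sbound}
For all $w$, we have $|S(w)|\le C^{m(w)}\pi(w)$.
\end{proposition}
\begin{proof}
Let $a_1,\dots,a_m$ be the letters of the runs, with $m\geq 2$. Let $\Delta$ be the disc $|t|<2$ with two closed sectors of opening $\pi/2$ removed, which have vertices $\pm i$ and point away from $0$. On $\Delta$, the function $r(t)=\sqrt{1+t^2}$ satisfies $\operatorname{Re}r\ge c|r|$. For $t_j\in\Delta\setminus\{\pm1\}$, put
$$\bv^j=t_j\be_{a_j},\qquad \varrho_j=|r(t_j)|,\qquad\omega_{jl}=\varrho_j+\varrho_l+|\bv^j-\bv^l|.$$
All constants below are independent of $m$ and $t$. Note that $\omega_{jl}\le C$, and that $\omega_{jl}\ge c$ if $a_j\ne a_l$.

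\emph{Step 1.} If $a_l=1$, then $d(\bv^j,\bv^l)=1-t_l$. We claim that
\begin{equation}\label{denom}
|d(\bv^j,\bv^l)|\ge c\,\omega_{jl}\qquad\text{if }a_l\ne1.
\end{equation}
In this case $|h_{\bv^l}|\ge1/2$, which settles $a_j=1$. If $a_j\neq1$, then $d=h_{\bv^l}(1+\epsilon\chi_j\chi_l)$, where $\chi=t/(1+r(t))$. Here $\epsilon=1$ for $a_j=a_l$, and $\epsilon=\pm i$ otherwise. Since $\chi^2=(r-1)/(r+1)$, we have $1-|\chi|\ge c\varrho$, so $|d|\ge c(\varrho_j+\varrho_l)$. If $\varrho_j$ and $\varrho_l$ are both small, then $\chi_j\approx t_j$ and $\chi_l\approx t_l$ are near $\pm i$. In that case $|d|\ge c$, unless $a_j=a_l$ and $t_j,t_l$ are near the same point. But then $|\bv^j-\bv^l|\le C(\varrho_j^2+\varrho_l^2)$. This proves \eqref{denom}.

\emph{Step 2.} Let $\I$ be the class of strictly upper triangular $m\times m$ matrices with $|X_{jl}|\le C^{l-j}\varrho_j\varrho_l$. Let $\G$ be the class of upper triangular matrices with
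$$|g_{jj}|\le C,\qquad|g_{jj}-g_{ll}|\le C\omega_{jl},\qquad|g_{jl}|\le C^{l-j}\varrho_j\varrho_l/\omega_{jl}\quad(j<l).$$
Since $\varrho_k^2\le\omega_{jk}\omega_{kl}$, the product of two strictly triangular members of $\G$ lies in $\I$. It follows that $\G$ is an algebra, $\I$ is an ideal of it, and $[\G,\G]\subset\I$. Unipotent members of $\G$ have inverses in $\G$.

For positive weights $\nu=(\nu_2,\dots,\nu_m)$, say that a triple $Y$ has \emph{type} $\nu$ if it is upper triangular, has diagonal $(\bv^j)$, and satisfies
$$|Y_{jl}|\le C^{l-j}\varrho_j\varrho_l\,\nu_{j+1}\cdots\nu_l\qquad(j<l).$$
Our maps commute with conjugation by diagonal matrices. So a map which takes type $\nu$ to type $1$ also takes type $\nu\nu'$ to type $\nu'$.

\emph{Step 3.} Put $\nu^\pm_l=|1\mp\bv^l_1|$. Let $Y$ have type $\nu^+$, and let $Y^\circ$ be its strictly triangular part. By \eqref{riccati},
$$d(\bv^j,\bv^l)\beta_{jl}=(Y_-^\circ+\beta Y_1^\circ+\beta^2Y_+^\circ)_{jl}+\bv^l_+\sum_{j<k<l}\beta_{jk}\beta_{kl}.$$
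This determines $\beta_{jl}$ by induction on $l-j$, and continues it analytically in $t$. Each term on the right obeys the bound defining $\I$ when the earlier entries obey the bound defining $\G$. If $a_l\ne1$, we divide by $d$ using \eqref{denom}. If $a_l=1$, the last sum is absent, and every other term contains a factor from column $l$ of $Y^\circ$, whose bound includes $|1-t_l|$.

The constants on the successive superdiagonals are thus majorized by the coefficients of the analytic solution, vanishing at $x=0$, of
$$b=Cb^2+\frac{Cx}{1-Cx}(1+b)^2.$$
So $\beta,h\in\G$, and $\Psi(Y)$ has type $1$ by \eqref{darboux}. The same observation about columns shows that $h\operatorname{diag}(h)^{-1}$ is a unipotent member of $\G$.

If $Y$ has type $\nu^+\nu^-$, then $Y$ and $\Psi^\rho Y$ have type $\nu^+$, and $U(Y)$ has type $1$. By \eqref{gamma}, $\gamma(Y)$ is a unipotent member of $\G$, so $U_1(Y)$ has type $1$. Using all three axes, $S'$ takes type $(|1-t_l^2|)$ to type $1$. Reversing the indices, $S''$ takes type $(|1-t_{l-1}^2|)$ to type $1$.

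\emph{Step 4.} Let $Y$ be bidiagonal, with $Y_{l-1,l}=\be_{a_l}$. It has type $(1/(\varrho_{l-1}\varrho_l))$. Since $|1-t^4|=|1-t^2|\varrho^2$, the function
$$W(t)=\wt S(Y)_{1m}\prod_{l=2}^m(1-t_{l-1}^4)(1-t_l^4)$$
satisfies $|W|\le C^m\prod_j|1+t_j^2|$. In particular, it extends holomorphically to $\Delta^m$.

By the transfer theorem of Flajolet and Odlyzko \cite{FO}, a holomorphic function on $\Delta$ which is bounded by $|1+t^2|$ has $k$-th coefficient at most $C(k+1)^{-2}$. Applying this in each variable, the coefficients of $W$ have absolute sum at most $C^m$. Hence the coefficient of $t_1^{k_1}\cdots t_m^{k_m}$ in $\wt S(Y)_{1m}$ has norm at most $C^m\prod_{1<j<m}(k_j+1)$. This norm is $|S(a_1^{k_1}a_2^{k_2+1}\cdots a_m^{k_m+1})|$.
\end{proof}

Fix letters $a,b$. For a kernel $G$, let $J_G$ be the $3\times3$ matrix whose $(c',c)$ entry is the sum of $G(a^kcb^l)s^kt^l$ over all $k,l\ge0$ with $[a^kcb^l]=c'$. This is the action of $G$ on the corner of a triangular $2\times2$ triple with diagonal $(s\be_a,t\be_b)$. Hence $J_{F\circ G}=J_FJ_G$ and $J_{\Phi_\tau}=e^{\tau L}$ for a matrix $L$. For example,
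\begin{equation}\label{L}
L=\begin{pmatrix}0&0&t\\0&0&s\\t&s&0\end{pmatrix}\qquad\text{if }(a,b)=(1,2).
\end{equation}

\begin{proposition}\label{linear}
\begin{itemize}
\item[a)] Let $a\ne b$. There are real power series $\alpha,\alpha'$ in $s^2,t^2$, with summable coefficients, such that
$$LJ_S=\frac{\alpha L+\alpha'L^2}{(1-s^2)(1-t^2)},\qquad \alpha+\alpha'\sqrt{s^2+t^2}>0\ \text{ on }[0,1]^2.$$
\item[b)] If $c\ne a$, then $K_\tau(a^kca^l)=K_\tau(a^kc)K_\tau(ca^l)$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $Y$ be a triangular $2\times2$ triple with generic small diagonal $(\bu,\bv)$ and corner $\xi\in\C^3$. The Nahm flow acts on $\xi$ with generator $\wt L\xi=-i(\bu-\bv)\times\xi$. Let $\zeta$ be one of the two roots of $A(\bu;\zeta)=A(\bv;\zeta)$. A dressing multiplies $A(\xi;\zeta)$ by $g_+(\bu)/g_+(\bv)$. In particular, this functional of $\xi$ is a left eigenvector of $\wt L$, with eigenvalue
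$$\lambda=-(\bu_1-\bv_1)-2\zeta(\bu_+-\bv_+).$$
The two roots give the two nonzero eigenvalues.

For $\Psi$, we have $(1-\beta_\bu/\zeta)g_+(\bu)=(1-\beta_\bv/\zeta)g_+(\bv)$ and $d(\bu,\bv)=g_+(\bv)+\zeta\bv_+(1-\beta_\bu/\zeta)$. Therefore,
$$d(\bu,\bv)\frac{g_+(\bu)}{g_+(\bv)}=g_+(\bu)+\zeta\bv_+-\beta_\bv\bv_+=\frac{r_\bu+r_\bv+\lambda}2.$$
So, modulo $\ker\wt L$, the map $\Psi$ acts on $\xi$ as $(r_\bu+r_\bv+\wt L)/(2d(\bu,\bv))$. Conjugation by $1+\gamma$ acts trivially, since $\gamma=1$ at scalar points. Thus $\wt S$ acts as $M(\bu,\bv;\wt L)$, where $M$ is a product of twelve such factors. Six are evaluated at rotations of $(\bu,\bv)$, and six at rotations of $(-\bv,-\bu)$. By continuity, this holds for nongeneric small $\bu,\bv$ too.

a) We use \eqref{twist} and take matrix entries between the $+1$ eigenvectors of $\sigma_a$ and $\sigma_b$. All three $\sigma_c$ have nonzero entries there. So $L$ and $J_S$ are simultaneously conjugate to their counterparts at $(\bu,\bv)=(s\be_a,t\be_b)$.

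Four of the twelve functions $d$ are $1\pm s$ and $1\pm t$. The others do not vanish on the closed unit bidisc, by \eqref{denom}. Define $\alpha+\alpha'\lambda$ by reducing $(1-s^2)(1-t^2)M$ modulo $\lambda^2=s^2+t^2$. The function $\sqrt{1+t^2}$ has summable coefficients, and so do $\alpha,\alpha'$ by Wiener's lemma. They are even in $s$ and in $t$ by the half-turn symmetry, and real because $J_S$ is real. For $s,t\in[0,1]$ and $\lambda=\sqrt{s^2+t^2}$, every numerator $r_\bu+r_\bv+\lambda$ is positive. So $\alpha+\alpha'\lambda$ never vanishes on $[0,1]^2$, and it equals $1$ at the origin.

b) If $\bu,\bv$ lie on a generic line through $0$, the roots $\zeta$ depend only on the line. The form $g_+(\bu)/g_+(\bv)$ of the multipliers then gives
$$M(s\be,-t\be;s+t)=M(s\be,0;s)\,M(0,-t\be;t)$$
for generic unit vectors $\be$, and hence for all of them. For $b=a$, the matrices $L$ and $J_S$ preserve the span of the two letters other than $a$, and there $L$ is $s+t$ times their exchange. Taking entries between the $+1$ and $-1$ eigenvectors of $\sigma_a$, we obtain
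$$\sum_{k,l}K_\tau(a^kca^l)s^kt^l=e^{\tau(s+t)}M(s\be_a,-t\be_a;s+t).$$
The assertion follows.
\end{proof}

\section{Positivity on words with few runs}

\begin{lemma}\label{crude}
For a parsing of $w$, let $\operatorname{vol}$ be the volume of the valid assignments of times in $[0,\theta]$ to its inner cuts alone. Then
$$\sum_{w=w_1\cdots w_r}\operatorname{vol}\cdot\prod_k\pi(w_k)\le(Ce^{4\theta})^{m(w)}\pi(w).$$
In particular, $|K_\tau(w)|\le C_\tau^{m(w)}\pi(w)$.
\end{lemma}
\begin{proof}
Consider a run of length $k$, together with its two end sites. No block of length at least $2$ is constant, so the cuts in the run form an interval. These intervals determine the parsing. The interval is empty exactly when the run is an inner run of a block, and then the run contributes $k$.

An interval of $j$ sites has at most $k+1$ positions, and only one for the first or last run. Its $j-2$ middle sites alternate in color, so they must be deleted from the ends. They contribute a volume at most $(2\theta)^{j-2}/(j-2)!$, and the remaining sites contribute at most $(1+\theta)^2$. We sum over $j$ and multiply over the runs.

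The last assertion follows from Proposition \ref{Sbound}, since the blocks which are not letters have at most $2m(w)$ runs in total.
\end{proof}

Let $D$ be a nonnegative matrix on a countable set, with finitely many nonzero entries in each row. An eigenvector $\psi\ge0$ of $D$ is \emph{minimal} if every nonnegative eigenvector with the same eigenvalue, which is bounded by a multiple of $\psi$, is itself a multiple of $\psi$. The following argument is standard.

\begin{lemma}\label{choquet}
Every nonnegative solution $(\varphi_\theta)_{\theta\in\mathbb R}$ of $\partial_\theta\varphi=D\varphi$ is an integral of solutions $e^{\lambda\theta}\psi$, where $\lambda\ge0$ and $\psi$ is minimal.
\end{lemma}
\begin{proof}
Choose positive numbers $c_{n,x}$ such that $\sum_{n\in\mathbb N}\sum_xc_{n,x}\varphi_n(x)\le1$. Solutions increase in $\theta$, so by the Arzel\`a--Ascoli theorem those satisfying this inequality form a compact metrizable convex set. Its nonzero extreme points lie on extreme rays of the cone of all nonnegative solutions, and Choquet's theorem applies. On an extreme ray, the inequality $\varphi_{\theta-s}\le\varphi_\theta$ for $s\geq 0$ forces $\varphi_\theta=e^{\lambda\theta}\psi$, and extremality makes $\psi$ minimal.
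\end{proof}

A word of the form $a^kcb^l$, with $k,l\ge0$, will be called \emph{simple}.

\begin{lemma}\label{simple}
For all large $T$, we have $K_T(w)\ge1$ for every simple admissible word $w$.
\end{lemma}
\begin{proof}
By Proposition \ref{linear} b), we may assume $a\ne b$ and $|w|\ge2$. Put
$$F_j=\sum_{n\ge0}\frac{T^{2n+j}(s^2+t^2)^n}{(2n+j)!},\qquad\text{so that}\quad e^{TL}=1+F_1L+F_2L^2.$$
Let $Z_T(k,l)$ be the coefficient of $s^{2k}t^{2l}$ in $F_j/((1-s^2)(1-t^2))$. We let $s^2$ and $t^2$ act on $Z_T$ by lowering $k$ and $l$.

The coefficients of $J_S$ are bounded, and
$$J_{K_T}=J_S+(F_1+F_2L)LJ_S,\qquad(e^{TL}-1)L=\partial_T(e^{TL}-1)-L.$$
By \eqref{L}, each entry of $e^{TL}-1$ is $F_0-1$, or a monomial times $F_1$ or $F_2$. Since $\Phi_T(w)>0$, Proposition \ref{linear} a) gives
$$K_T(w)=\big((\alpha+\alpha'\partial_T)Z_T\big)(k,l)+O(1)$$
for some $j\in\{0,1,2\}$ and $k,l\ge0$ which are not all three zero. In particular, $Z_T(k,l)\ge T$ for $T\ge2$.

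We have $s^2Z\le Z$ and $t^2Z\le Z$, and the same holds for $\partial_TZ$. Also $\partial_T^2Z=(s^2+t^2)Z+O(1)$. As $Z_T(k,l)$ is a polynomial in $T$ with nonnegative coefficients, the Cauchy--Schwarz inequality gives $\partial_TZ_T(k,l)\le CZ_T(k,l)$.

Take any sequence $(T,j,k,l)$ with $T\to\infty$. Along a subsequence, the functions
$$Z_{T+\theta}(k-k',l-l')/Z_T(k,l),\qquad k',l'\ge0,$$
and their first derivatives in $\theta$ converge. The limits form a solution of $\partial_\theta\varphi=D\varphi$ with
$$D=\begin{pmatrix}0&1\\s^2+t^2&0\end{pmatrix}.$$
The shifts $s^2,t^2$ commute with $D$ and are bounded by $D^2$. So they act by nonnegative scalars on each minimal eigenvector, and the eigenvalue of $D$ there is $\sqrt{s^2+t^2}$. By Lemma \ref{choquet} and dominated convergence,
$$\frac{K_T(w)}{Z_T(k,l)}\longrightarrow\int\big(\alpha+\alpha'\sqrt{s^2+t^2}\big)\,d\nu(s,t)$$
for a probability measure $\nu$. Its even moments are at most $1$, so it is supported on $[0,1]^2$. The limit is therefore bounded below by a fixed positive number, and the lemma follows.
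\end{proof}

\begin{lemma}\label{negligible}
Fix $\ell$, $B$, and an admissible word $y$ which is not simple. Then
$$\Phi_T(u\,[y]\,v)/\Phi_T(uyv)\rightarrow0\qquad\text{as }T\to\infty,$$
uniformly over the admissible words $uyv$ with at most $\ell$ runs and length at most $BT$.
\end{lemma}
\begin{proof}
Take a sequence of such words with $T\to\infty$. After passing to a subsequence, they consist of fixed words, one of which contains $y$, separated by constant stretches whose lengths tend to infinity.

Between stretches with letters $a$ and $b$, we move all initial $a$'s and final $b$'s into the stretches, and call what is left the \emph{core}. Letters which could go either way are moved to the left. The first and last cores have a stretch on at most one side. A \emph{state} records the cores and the changes in the lengths of the stretches after finitely many merges. Let $D$ be the matrix of merges on these states, and let $D_0$ be the part of $D$ acting at the core which corresponds to $y$. Then $D_0$ commutes with $D$.

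By \eqref{flow} and the bound on the length, a state reached by $k$ merges has weight at most $B^k\Phi_T(uyv)$. After dividing by $\Phi_T(uyv)$, a further subsequence of $\Phi_{T+\theta}$ converges to a solution of $\partial_\theta\varphi=D\varphi$. By Lemma \ref{choquet}, it suffices to show that every minimal $\psi$ vanishes at $u[y]v$. Minimality gives $D_0\psi=\lambda\psi$ for some $\lambda\ge0$, and we may assume $\lambda>0$. Then $\psi$ vanishes on the states where no merge is possible at our core.

In all other states, two merges at this core can remove two letters from its left stretch and change nothing else. This operation commutes with merges, so it takes $\psi$ to an eigenvector of $D$ bounded by $\lambda^2\psi$. Hence it multiplies $\psi$ by $s^2$ for some $s\ge0$. We define $t$ in the same way on the right. If a stretch is absent, the corresponding number is $0$.

On cores of length at least $2$, write $D_0=Q+Q'+J$. Here $Q$ and $Q'$ merge an end letter of the core with a letter of the adjacent stretch, and $J$ consists of the merges inside the core. The operators $Q,Q'$ commute and preserve the length of the core, their squares are the two removals above, and $J$ shortens the core.

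We claim that $\lambda\le s+t$. Consider the shortest cores which occur in the support of $\psi$. If their length is at least $2$, then $\lambda\psi=(Q+Q')\psi$ on cores of this length, so $\lambda$ is one of $\pm s\pm t$. If their length is at most $1$ and the two stretches have different letters, then $D_0^2\psi=(s^2+t^2)\psi$ there. In the remaining cases, the core is one letter and $D_0=Q+Q'$ again. This proves the claim.

On a core of length at least $2$, iterating $\lambda\psi=(Q+Q')\psi+J\psi$ gives
$$\psi\ge\sum_{k,l\ge0}\lambda^{-2k-2l-1}\binom{2k+2l}{2k}s^{2k}t^{2l}\,J\psi.$$
The series diverges because $\lambda\le s+t$. So $J\psi=0$.

Since $y$ is not simple, it contains at least two letters of the core. Any reduction of $y$ to a letter must therefore use a merge from $J$. After this merge $\psi$ vanishes, and it vanishes at all later states because it is a nonnegative eigenvector.
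\end{proof}

\begin{proposition}\label{base}
For each $\ell$, there are $\tau$ and $c>0$ such that $K_\tau(w)\ge c\,\pi(w)$ for all admissible $w$ with $m(w)\le\ell$.
\end{proposition}
\begin{proof}
Constants may depend on $\ell$. Fix $\tau_0$ as in Lemma \ref{simple}. Let $G$ be the restriction of $K_{\tau_0}$ to simple words, and let $H=|K_{\tau_0}-G|$. Then $H\le C\pi$ on words with at most $\ell$ runs.

Call a run \emph{long} if it has at least $8$ letters. Let $w^\circ$ be obtained from $w$ by shortening each long run to length $2$ or $3$, preserving its parity. We claim that $w$ has at least $8^{-\ell}\pi(w)$ parsings into simple blocks with parent $w^\circ$. Divide the excess of each long inner run into two positive even parts, placed at its two ends. For a long first or last run, place all the excess at its junction. Where a long run meets a short one, attach the part to the adjacent letter of the short run. Where two long runs meet, attach both parts to the first remaining letter of the right run. This proves the claim. In particular, $(\Phi_T\circ G)(w)\ge c\pi(w)$ for $T\ge1$.

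Put $M=(\Phi_T\circ(G+H))(w)$. By Lemma \ref{crude} at time $2T$, the parsings with more than $BT$ blocks contribute at most $2^{1-BT}e^{CT}\pi(w)$ to $M$. This is $o(M)$ for a large fixed $B$.

In every other term which contains a factor $H(w')$, replace the first such block by the parsings of $w'$ constructed above. Their parent $(w')^\circ$ is not simple and belongs to a fixed finite set. By Lemma \ref{negligible}, the old term is $o(1)$ times the sum of the new ones. Each new term arises at most $C$ times, since the replaced part consists of boundedly many consecutive blocks and contains a junction of $w$.

Hence $M-(\Phi_T\circ G)(w)=o(M)$, uniformly in $w$. This difference bounds $|K_{\tau_0+T}(w)-(\Phi_T\circ G)(w)|$, and the proposition follows.
\end{proof}

\section{Positivity on all words}

\subsection{Cutting and gluing}
A word is \emph{tame} if its runs have length at most $3$, and a parsing is tame if its parent is. A \emph{pad} is a nonconstant word of length $4$. A \emph{window} consists of six consecutive inner runs. A site strictly inside a run of length $k$ has \emph{weight} $1/k$, and a junction between runs of lengths $k,k'$ has weight $1/(kk')$. Cutting a word at a site inside a window multiplies the total product of the factors $\pi$ by this weight.

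\begin{lemma}\label{split}
Take $r-1$ windows in $w$, separated from each other and from the ends by at least two runs. One can choose a color in each window so that its sites there have total weight at least $1/4$, and cutting at one such site in each window always gives a tame parsing. Summing over these parsings,
$$\sum\prod_k\pi(w_k)\ge4^{-r}\pi(w).$$
\end{lemma}
\begin{proof}
We first show that in every window, three colors have weight at least $1/4$. If the first four runs have length at most $2$, use their middle junction and its two neighboring sites. Otherwise, one of these runs has length at least $3$, and both of its colors have weight at least $1/4$. The site one step after this run has a third color. If the next run has length at least $2$, that run gives this color weight at least $1/3$. If it has length $1$, then either this site has weight at least $1/2$, or it begins a run of length at least $3$.

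Now choose the colors from left to right, avoiding the two preceding ones and counting the left end of $w$ as the first cut. In the last window, avoid instead the preceding color and the color of the right end. The blocks are admissible, and equal adjacent letters can occur only among the last three letters of the parent.
\end{proof}

If $n\ge20$ and $m(w)\ge2n$, evenly spaced windows give tame parsings with $\lfloor m(w)/n\rfloor$ blocks, each having between $n/2$ and $2n$ runs. We call a parsing with these properties an \emph{$n$-parsing}.

\begin{lemma}\label{glue}
If $w$ is admissible and its runs have length at most $9$, then $\Phi_\theta(w)\ge(c\theta)^{|w|-1}$.
\end{lemma}
\begin{proof}
By homogeneity, let $\theta=1$. Words with fewer than $80$ runs are covered by Lemma \ref{merge}. Otherwise, take a $20$-parsing with parent $y$. Its blocks have bounded length, so
$$\Phi_1(w)\ge\Phi_{1/2}(y)\prod\Phi_{1/2}(w_k)\ge c^{|w|}\Phi_1(y).$$
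Since $y$ is tame and admissible and $|y|\le|w|/20$, we may iterate.
\end{proof}

The next lemma will let us cut a merge sequence into independent parts. Let $\Phi^{**}_\theta(y)$ be the volume of the valid assignments of times in $[0,\theta]$ to all sites of $y$, including its ends. Let $\Phi^*_\theta(y)$ be the corresponding volume when the left end is never deleted. The word $y$ may be empty.

\begin{lemma}\label{pads}
For any pads $p,p'$,
$$\Phi^{**}_\theta(y)\le\theta\sum_{q,q'}\Phi_\theta(qq'\,|\,pyp'),\qquad\Phi^*_\theta(y)\le\sum_{q'}\Phi_\theta(q'\,|\,yp'),$$
where $q,q'$ range over pads. The mirror image of the second inequality also holds.
\end{lemma}
\begin{proof}
A valid order of deletion is determined by its first $|y|$ steps. Each step is a merge or the removal of an end letter. We imitate these steps on the padded word. A merge is copied. When an end letter is removed, we adjoin it to the adjacent pad, and merge the resulting five letters to a new pad by Lemma \ref{merge}. The position of the new merge determines the original step, so this map on orders is injective. Comparing $\theta^{|y|+1}/(|y|+1)!$ with $\theta^{|y|}/|y|!$ gives the first inequality. In the second, the two normalizations agree.
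\end{proof}

\begin{lemma}\label{absorb}
Let $G\ge0$ be a kernel, $R_\theta=\Phi_\theta\circ G$ and $0<\delta\le1$. Suppose that $H\ge0$ is supported on admissible words and
\begin{equation}\label{hyp}
H(w)\le\sum\varepsilon^r\prod_{k\le4\text{ or }k>r-4}G(w_k)\prod_{4<k\le r-4}R_\theta(w_k),
\end{equation}
where the sum is over the tame parsings with $r\ge10$ blocks. There is an absolute constant $c$ such that, if $\varepsilon\le c\delta/(1+\theta)$, then
$$\Phi_\theta\circ(G+H)\le R_{\theta+\delta}.$$
\end{lemma}
\begin{proof}
The terms without a factor $H$ sum to $R_\theta$. Consider a term with $j\ge1$ factors $H$. These blocks divide the cuts into $j+1$ intervals. Restricting the times to each interval, we bound the factor $\Phi_\theta$ by a product of $j-1$ volumes $\Phi^{**}_\theta$ and two one-sided volumes.

Expand each $H$ by \eqref{hyp}. Its first four and last four blocks have pads as parents, and we use these pads in Lemma \ref{pads}. Now sum over the $G$-parsings of each padded interval. The pads are recovered as the outermost four blocks, so nothing is counted twice. The sum of $\Phi_\theta(qq'|\cdot)\prod G$ is a sum of products of eight factors $R_\theta$, and each end interval similarly gives four.

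Together with the middle blocks from \eqref{hyp}, we obtain a parsing of the whole word. Its parent $y$ is a concatenation of pads and tame words, and its weight is at most $\theta^{j-1}\varepsilon^{|y|}\prod R_\theta$. Each such parsing occurs at most $2^{|y|}$ times, according to which of its letters belong to pads. The runs of $y$ have length at most $9$. By Lemma \ref{glue}, $(2(1+\theta)\varepsilon)^{|y|}\le\Phi_\delta(y)$. So all the terms with a factor $H$ sum to at most $\Phi_\delta\circ R_\theta-R_\theta$.
\end{proof}

\subsection{Induction on scales}
Call a kernel $G$ \emph{$N$-regular} if there is $\ell\in[10^6,N]$ such that $G$ vanishes on words with more than $\ell$ runs, and
$$e^{-N^2}\pi\le G\le e^{N^2}\pi$$
on the other admissible words. We keep the notation $R_\theta=\Phi_\theta\circ G$.

\begin{lemma}\label{cut}
Let $G$ be $N$-regular, $\theta\le2N$, $\delta=N^{-20}$ and $n\ge10N$. If $w$ is admissible and $m(w)\ge10n$, then
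$$R_\theta(w)\le\sum_{n\text{-parsings}}\ \prod_k e^{CN^2}R_{\theta+\delta}(w_k).$$
\end{lemma}
\begin{proof}
Choose evenly spaced windows and their colors as in Lemma \ref{split}. Enlarge each window symmetrically to a zone of $100$ runs. In a parsing which contributes to $R_\theta(w)$, call the union of the blocks that contain letters of a zone its \emph{buffer}. The buffers are disjoint and have at most $2\ell+100$ runs.

We restrict the times separately to the inner cuts of each buffer, and to each of the remaining intervals of cuts. A buffer contains at most $101$ blocks which are not letters. For a fixed buffer $b$, Lemma \ref{crude} therefore bounds the sum over its parsings by $e^{CN^2}\pi(b)$.

Cut $b$ at a site of the chosen color in its window. Then parse each half into four blocks by Lemma \ref{split}, using evenly spaced windows. These blocks have at most $\ell$ runs, and the two parents are pads. By the lower bound on $G$, the number $\pi(b)$ is at most $e^{CN^2}$ times the sum of $\prod G$ over these parsings into eight blocks.

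The central cuts form an $n$-parsing of $w$. Apply Lemma \ref{pads} inside each of its blocks $w_k$. The resulting words of length $8$ or $4$ are nonconstant and have sum $[w_k]\ne0$, so $\Phi_\delta$ is at least $\delta^7/7!$ on them. Summing over the $G$-parsings of $w_k$, as in the previous proof, gives at most $e^{CN^2}(\Phi_\delta\circ R_\theta)(w_k)$.
\end{proof}

\begin{theorem}\label{positive}
There is $\tau$ such that $K_\tau(w)>0$ for every admissible word $w$.
\end{theorem}
\begin{proof}
Let $\mathcal H(\tau,N)$ be the following statement: there are an $N$-regular kernel $G$ and $\theta\in[1/N,N]$ such that
\begin{equation}\label{ind}
|K_\tau-R_\theta|\le R_{\theta+\delta}-R_\theta,\qquad\delta=N^{-20}.
\end{equation}
We will use twice the following observation. If $G\ge0$ and $H=|K_\tau-G|$, then
\begin{equation}\label{major}
|K_{\tau+\theta}-\Phi_\theta\circ G|\le\Phi_\theta\circ(G+H)-\Phi_\theta\circ G.
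\end{equation}

\emph{The first scale.} Let $\ell=10^6$, and take $\tau_1$ from Proposition \ref{base}. Let $G$ be the restriction of $K_{\tau_1}$ to words with at most $\ell$ runs, and let $H=|K_{\tau_1}-G|$. Then $G$ is $N$-regular for all large $N$. By Lemmas \ref{crude} and \ref{split}, we have $H(w)\le\sum\prod C\pi(w_k)$, where the sum is over $10^5$-parsings. These have $r\ge10$ blocks.

On each block, $G\ge c\pi$. Using the $20$-parsings of the block and Lemma \ref{glue}, we also get $R_N\ge cN^{2000}\pi$ there. Since $r-8\ge r/5$, inequality \eqref{hyp} holds with $\theta=N$ and $\varepsilon=CN^{-400}$. Lemma \ref{absorb} and \eqref{major} give $\mathcal H(\tau_1+N,N)$ for all large $N$.

\emph{The next scale.} Assume $\mathcal H(\tau,N)$, where $N$ exceeds a large absolute constant, and put $N'=N^{10}$. Lemma \ref{crude} gives the upper bound in
$$e^{-CN^2m(w)}\pi(w)\le R_\theta(w)\le R_{2\theta}(w)\le e^{CN^2m(w)}\pi(w)$$
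for admissible $w$. The lower bound follows from $R_\theta\ge G$ if $m(w)<80$, and from a sum over $20$-parsings and Lemma \ref{glue} otherwise. Since $R_\theta(w)$ is a polynomial in $\theta$ with nonnegative coefficients, its logarithm is convex in $\log\theta$. Hence
$$R_{\theta+2\delta}(w)\le e^{C\delta N^3m(w)}R_\theta(w)\le\tfrac32R_\theta(w)\qquad\text{if }m(w)\le N'.$$
By \eqref{ind},
\begin{equation}\label{compare}
\tfrac12R_\theta(w)\le K_\tau(w)\le\tfrac32R_\theta(w)\qquad\text{if }m(w)\le N'.
\end{equation}
So the restriction $G'$ of $K_\tau$ to these words is $N'$-regular.

Put $H=|K_\tau-G'|$. Then $H\le R_{\theta+\delta}$, and Lemma \ref{cut} with $n=N'/10$ gives
$$H(w)\le\sum_{n\text{-parsings}}\ \prod_ke^{CN^2}R_{\theta+2\delta}(w_k).$$
On each block $w_k$, we have $R_{\theta+2\delta}\le3G'$. Every monomial of $R_\theta(w_k)$ has degree at least $m(w_k)/N-1\ge N^9/20-1$ in $\theta$. With $\theta'=1/N$, the lower bound in \eqref{compare} therefore gives
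\begin{align*}
(\Phi_{\theta'}\circ G')(w_k)&\ge\tfrac12R_{\theta+\theta'/2}(w_k)\ge\tfrac12\Big(1+\frac1{2N^2}\Big)^{N^9/20-1}R_\theta(w_k)\\
&\ge e^{N^6}R_{\theta+2\delta}(w_k).
\end{align*}
In the first inequality, we used $2^{-|y|}\Phi_{\theta'}(y)=\frac12\Phi_{\theta'/2}(y)$. Thus \eqref{hyp} holds for $G'$ and $\theta'$, with $\varepsilon=e^{CN^2-N^6/5}$. Lemma \ref{absorb}, with $(N')^{-20}$ in place of $\delta$, and \eqref{major} give $\mathcal H(\tau+1/N,N')$.

Iterating, we get scales $N_j\to\infty$ and times $\tau_j$ which increase to a finite limit $\tau$. By \eqref{compare}, $K_{\tau_j}$ is positive on the admissible words with at most $N_j$ runs. A subword has no more runs than the word itself, so the same is true of $K_\tau=\Phi_{\tau-\tau_j}\circ K_{\tau_j}$.
\end{proof}

\section{Main theorem}

We now prove Theorem \ref{main} a). Fix $K=K_\tau$ with $\tau$ so large that both Theorem \ref{positive} and Lemma \ref{simple} apply. Let $z>0$ be small, so that the series and dressings defining $K$ converge on all matrix triples of norm at most $10z$.

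\subsection{Construction}
Put $z_a=\sum_{[w]=a}K(w)z^{|w|}$. Then $\wt K_a(z\sigma)=z_a\sigma_a$. Dressings preserve the relation $A(Y;\zeta)^2=0$, which holds for $Y=z\sigma$ and does not depend on the labeling of the axes. Hence $\sum n_a^2z_a^2=0$ whenever $\sum n_a^2=0$. So the $z_a$ have a common value $z'$.

Let $(\xi_k)$ be the increments of the coloring in Theorem \ref{HL}. Independently replace each $\xi_k$ by a block $w$ with $[w]=\xi_k$, chosen with probability $K(w)z^{|w|}/z'$. Let $W_n$ be the concatenation of the first $n$ blocks, and let $\bar n<\infty$ be the mean length of a block. The limits
$$\mu(u)=\lim_{n\to\infty}\frac{\E\,\#\{\text{occurrences of $u$ in }W_n\}}{n\bar n}$$
exist by stationarity, and define a stationary law on $\{1,2,3\}^\Z$. Let $X$ be the coloring with these increments and an independent uniform value of $X_0$.

\subsection{One-dependence}
For a triple $Y$, put
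$$\Theta_n(Y)=\E\big[Y_{\xi_1\cdots\xi_n}\otimes\bar\sigma_{\xi_1\cdots\xi_n}\big],\qquad \hat Y=\wt K(zY)/z'.$$
By \eqref{twist}, if $\|Y_a\|\le10$ for all $a$, then
\begin{equation}\label{theta}
\E\big[Y_{W_n}\otimes\bar\sigma_{W_n}\big]=\Theta_n(\hat Y).
\end{equation}

Fix words $u=u_1\cdots u_k$ and $v=v_1\cdots v_l$. Let
$$E'_a=|0\rangle\langle0|+\sum_{j:\,u_j=a}|j-1\rangle\langle j|,\qquad E''_a=|l\rangle\langle l|+\sum_{j:\,v_j=a}|j-1\rangle\langle j|.$$
Then $\langle0|E'_w|k\rangle$ is the indicator that $w$ ends with $u$, and $\langle0|E''_w|l\rangle$ is the indicator that $w$ begins with $v$. For $2\times2$ contractions $x,y$, consider the bridge
$$Y=(Y',\ |k\rangle\otimes x,\ \langle0|\otimes y,\ Y''),\qquad Y'=E'\otimes\sigma,\quad Y''=E''\otimes\sigma.$$
We evaluate the upper right block of \eqref{theta} between $\langle0|\otimes\Omega^*$ and $|l\rangle\otimes\Omega$.

A product of the $Y_a$ passes from the first block to the third in exactly two consecutive letters $a,b$. Also $\sigma_a\sigma_b\otimes\bar\sigma_a\bar\sigma_b=\sigma_{a+b}\otimes\bar\sigma_{a+b}$, and all these matrices fix $\Omega$. So the left side is
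\begin{equation}\label{left}
n\bar n\sum_{g\in V}\mu_g(u,v)\tr(x\sigma_gy\sigma_g)+o(n).
\end{equation}
All other blocks of \eqref{theta} are bounded in $n$. Consequently, a fixed unipotent conjugation changes the upper right block by $O(1)$. By Proposition \ref{bridge}, we may replace $\hat Y$ by a bridge $(\hat Y',\hat x,\hat y,\hat Y'')$.

The process $\xi$ satisfies \eqref{incr}. By \eqref{proj}, the upper right block of $\Theta_n$ at this bridge is therefore
$$\sum_{j+j'=n-2}\Theta_j(\hat Y')\,(\hat x\otimes1)\,\p\,(\hat y\otimes1)\,\Theta_{j'}(\hat Y'').$$
By \eqref{theta} and stationarity, the vector $(\langle0|\otimes\Omega^*)\Theta_j(\hat Y')$ is constant for $j\ge k$. The corresponding vector on the right is constant for $j'\ge l$. We divide by $n$ and compare with \eqref{left}. Since $\p$ has rank one, we obtain
\begin{equation}\label{rank}
\sum_{g\in V}\mu_g(u,v)\tr(x\sigma_gy\sigma_g)=f_u(x)f'_v(y),
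\end{equation}
where the linear functional $f_u$ depends only on $u$, and $f'_v$ only on $v$.

In the Pauli basis, the left side of \eqref{rank} is a diagonal bilinear form. Its entries are twice the four Fourier coefficients of the nonnegative function $g\mapsto\mu_g(u,v)$. The form has rank at most one, so this function is constant. Taking $x=y=1$ gives $\mu_g(u,v)=f_u(1)f'_v(1)/8$. Summing over $g$, and over $u$ or $v$ of a fixed length, identifies this product as $\mu(u)\mu(v)/4$. Thus \eqref{incr} holds, and $X$ is $1$-dependent.

\subsection{Alternating words}
We have $\mathbb P(X_0,\dots,X_n\in\{1,2\})=\mu(3^n)/2$, where $3^n$ is the constant word. Since $K(3^n1)\ge1$, we get $\mu(3^n)\ge cz^n$.

For the upper bound, we use $K\le C^{m}\pi$. If $z$ is small, summing over the other runs shows that the expected number of occurrences of $3^k$ inside one block is $O((k+1)z^k)$, whatever the sum of the block. An occurrence of $3^n$ either lies inside one block, or consists of a suffix of a block, $j$ one-letter blocks, and a prefix of a block. The probability that $j$ consecutive $\xi_k$ equal $3$ is $2/(j+2)!$. Hence
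$$\mu(3^n)\le Cn^3z^n\sum_{j\ge0}\frac{z^{-j}}{(j+2)!}=O(n^3z^n).$$
So $\mu(3^n)^{1/n}\to z$, which completes the proof of part a). \qed

\section{Two further results}

\subsection{Colorings with three colors}
We prove Theorem \ref{main} b). Holroyd and Liggett observed that their $3$-coloring is their $4$-coloring conditioned on the absence of one color. We use a limiting form of this conditioning.

Let $p$ be the law of the coloring from Section 7, and put
$$M=x_1+x_2+x_3,\qquad H=1-2x_0.$$
Since $p(x_0)=1/4$ and $p(fx_0^2g)=0$, equation \eqref{boolean} gives
$$p(fM)=\tfrac12p(f(1+H)),\qquad p(fMH)=\tfrac12p(fH).$$
Hence $p(fM^k)=2^{-k}p(f(1+kH))$, and the mirror identities hold as well. Letting $k\to\infty$, we get $p(Hw)\ge0$ and $p(HwH)\ge0$ for every monomial $w$. But $p(HM^nH)=2^{-n}p(H^2)=0$. So $p(HwH)=0$ for every monomial $w$ in $x_1,x_2,x_3$. For these monomials, define
$$q(w)=2^{|w|+1}p(Hw).$$
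Then $q\ge0$, $q(1)=1$ and $q(Mw)=q(wM)=q(w)$. Thus $q$ is the law of a stationary $3$-coloring. For such monomials $u,v$, we have $p(Hux_0)=p(Hu)/2$, so
\begin{align*}
p(HuM^2v)&=p(Hu)p(v)-p(Hu)p(x_0v)-p(Hux_0)p(v)\\
&=\tfrac12p(Hu)p(Hv).
\end{align*}
This says that $q(uM^2v)=q(u)q(v)$, which is $2$-dependence.

Finally, let $F=x_1+x_2$. Adding $3$ to all colors preserves $p$ and $F$, and exchanges $x_0$ with $x_3$. Hence
$$p(HF^n)=p((1-x_0-x_3)F^n)=p(F^{n+1}).$$
So $q(F^n)=2^{n+1}p(F^{n+1})$, and $q(F^n)^{1/n}\to2z$. \qed

\subsection{Quantum permutations of the colors}
Let $(u_{ab})_{a,b\in V}$ be the generators of Wang's quantum permutation group $A_s(4)$, see \cite{Wa}. A law $p$ is invariant under its linear coaction if
$$\sum_{b_1,\dots,b_n}p(x_{b_1}\cdots x_{b_n})\,u_{b_1a_1}\cdots u_{b_na_n}=p(x_{a_1}\cdots x_{a_n})1$$
for all $n$ and $a_1,\dots,a_n$. For a partition $\mathcal P$ of $\{1,\dots,n\}$, let $1_{\mathcal P}$ be the indicator of the words in $V^n$ which are constant on its blocks. It is known \cite{BS} that invariance holds if and only if each restriction of $p$ to $V^n$ is a linear combination of the $1_{\mathcal P}$ with $\mathcal P$ noncrossing.

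\begin{proposition}
For a stationary $1$-dependent $4$-coloring, the following are equivalent:
\begin{itemize}
\item[a)] Its law is invariant under the linear coaction of $A_s(4)$ on the colors.
\item[b)] It is the coloring of Holroyd and Liggett.
\end{itemize}
\end{proposition}
\begin{proof}
$b)\Rightarrow a)$: For a fixed order of deletion, the pairs of positions which are adjacent at some stage form a noncrossing graph. The indicator of its proper colorings is a combination of noncrossing $1_{\mathcal P}$, by inclusion and exclusion. Summing over the orders gives $B(x)$.

$a)\Rightarrow b)$: Suppose that the law first differs from that of Theorem \ref{HL} on words of length $n$, and let $f$ be the difference on $V^n$. By \eqref{boolean}, the sum of $f$ over any one coordinate is zero. Also, $f$ vanishes when two adjacent coordinates agree. Every noncrossing partition has a singleton, or a block which contains two adjacent points. So $f$ is orthogonal to all the noncrossing $1_{\mathcal P}$. Since it lies in their span, $f=0$, a contradiction.
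\end{proof}

\end{document}
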